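\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\s}{\mathbb S}
\newcommand{\0}{\Omega}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\ov}{\overline}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator*{\esssup}{ess\,sup}
\DeclareMathOperator*{\essinf}{ess\,inf}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

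\title[Capillary-gravity waves up to stagnation]{Capillary-gravity water waves with rough vorticity: continuation up to stagnation and regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the periodic capillary-gravity water waves which bifurcate from a laminar flow belong to a connected set of waves that comes arbitrarily close to horizontal stagnation. The conclusion holds without the further alternatives usual in global bifurcation with surface tension. The vorticity function may be the distributional derivative of any bounded measurable function, so that vortex sheets are allowed. The main new ingredient is a uniqueness theorem for Crapper's capillary waves, which assumes no periodicity, symmetry, or sign condition. We also show that every Lipschitz weak solution has real-analytic streamlines.
\end{abstract}

\maketitle

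\section{Introduction}\label{Sec:1}

This paper deals with periodic water waves of large amplitude that travel over a shear current under the action of gravity and surface tension. Short waves raised by the wind ride on a thin layer in which the current changes abruptly \cite{PB74}. This suggests a theory in which the vorticity may jump, be unbounded, or concentrate on streamlines.

For gravity waves with a smooth vorticity function, Constantin and Strauss \cite{CS04} constructed a connected set of waves along which the maximal horizontal velocity of the fluid approaches the wave speed. They later considered discontinuous vorticity in \cite{CS11}. With surface tension, waves of small amplitude were found by Wahl\'en \cite{W06} for H\"older continuous vorticity and by Martin and Matioc \cite{MM13} for piecewise constant vorticity. A.-V.~Matioc and B.-V.~Matioc \cite{MM14} obtained local bifurcation curves for every bounded vorticity function and proved that the streamlines are real-analytic. Martin and Matioc \cite{MaM14} extended the local existence result to vorticity in $L_r$ with $r>1$.

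The global results with surface tension are less definite than that of \cite{CS04}, because the nodal pattern of the small waves need not persist. Walsh \cite{Wa09} proved, for smooth vorticity and also for stratified flows, that the continuum contains a second laminar flow, or contains waves of arbitrarily large speed, or approaches stagnation. Wahl\'en and Weber \cite{WW23} allow overhanging profiles and critical layers, for vorticity functions of class $C^{2,1}_{\rm loc}$ with bounded derivative. Their theorem, like that of Ambrose, Strauss, and Wright \cite{ASW16} on interfacial waves, also ends in a list of alternatives.

Our first goal is to show that, for homogeneous flows, \emph{the continuum always approaches stagnation}. To our knowledge this is new even for irrotational waves, for which we prove in addition that the slope of the profile is unbounded along the continuum. We assume only that a primitive of the vorticity function is bounded. This covers integrable vorticity functions and finite measures, and it is necessary for the existence of a solution in our class. Our second goal is to prove the analyticity of the streamlines for weak solutions that are merely Lipschitz continuous, instead of being of class $C^{1+\alpha}$ as in \cite{MM14}.

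The main difficulty is that the continuum might escape to infinite speed while keeping away from stagnation. We show that fast waves look locally like irrotational capillary waves on deep water, and that all such waves belong to Crapper's explicit family \cite{Cr57}. Okamoto \cite{Ok05} proved this uniqueness property for periodic waves under a positivity assumption; we need it, and prove it, for all bounded solutions. As a consequence the number of crests of a fast wave is locally constant and grows with the speed, and this rules out the escape.

The paper is organized as follows. The model and the existence result, Theorem \ref{MT}, are presented in Section \ref{Sec:2}. In Section \ref{Sec:3} we reduce the problem to an equation for the profile. Sections \ref{Sec:4} and \ref{Sec:5} treat local bifurcation and regularity. The uniqueness of Crapper's waves is proved in Section \ref{Sec:6} and applied to fast waves in Section \ref{Sec:7}. Section \ref{Sec:8} contains the global argument and ends with the proof of Theorem \ref{MT}.

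\section{The governing equations and the existence result}\label{Sec:2}

\paragraph{\bf The governing equations}
Let $\s:=\R/2\pi\mathbb Z$. In the frame moving with the wave speed $c$, a fluid of unit density fills $\0_\eta:=\{(x,y):x\in\s,\ 0<y<\eta(x)\}$. Its velocity $(u,v)$ and pressure $P$ satisfy
\[
(u-c)u_x+vu_y=-P_x,\qquad (u-c)v_x+vv_y=-P_y-g,\qquad u_x+v_y=0.
\]
The bed and the surface are streamlines, and $P=P_0-\sigma\kappa$ on the surface, where $\kappa:=\eta''/(1+\eta'^2)^{3/2}$. The constants $\sigma>0$ and $g\ge0$ are fixed.

When $u<c$, the streamlines are graphs $y=h(q,p)$, $q=x$. They are labelled by the function $p$ with $\nabla p=(v,c-u)$ that vanishes on the surface. On the bed, $p$ equals the relative mass flux $p_0<0$, which we fix as well. The vorticity $u_y-v_x$ is a function $\gamma(p)$, and we let $\Gamma$ be a primitive of $\gamma$. On $\0:=\s\times(p_0,0)$ we set
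\[
U:=\frac1{h_p}=c-u,\qquad V:=\frac{h_q}{h_p}=-v,\qquad B:=\Gamma+\frac{U^2+V^2}2,\qquad \theta:=\arctan h_q.
\]
Thus $\eta=h(\cdot,0)$ and $\kappa=(\sin\theta)_q$ on $p=0$. If $d$ denotes the mean value of $\eta$, the height function formulation \cite{CS04,W06,MM14} reads
\begin{equation}\label{PB}
\left\{\begin{array}{rcll}
V_q&=&B_p&\text{in }\0,\\
\sigma\kappa&=&B+g(\eta-d)-\lambda/2&\text{on }p=0,\\
h&=&0&\text{on }p=p_0.
\end{array}\right.
\end{equation}
The parameter $\lambda$ is related to the usual Bernoulli constant by $Q=\lambda+2gd$, and the pressure is $P=P_0+Q/2-B-gy$. Adding a constant to $\Gamma$ merely shifts $\lambda$.

\begin{defn}\label{D:1}
Let $\Gamma\in L_\infty((p_0,0))$. A pair $(\lambda,h)\in\R\times W^1_\infty(\0)$ is a \emph{weak solution} of \eqref{PB} if $\essinf h_p>0$, $h(\cdot,p_0)=0$, and
\begin{equation}\label{WF}
\int_\0(V\phi_q-B\phi_p)\,d(q,p)+\int_{\s\times\{0\}}\Big[\Big(\frac\lambda2-g(\eta-d)\Big)\phi-\frac{\sigma\eta'\phi_q}{(1+\eta'^2)^{1/2}}\Big]dq=0
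\end{equation}
for all $\phi\in C^1(\ov\0)$ that vanish on $p=p_0$. It is \emph{laminar} if $h_q=0$.
\end{defn}

Test functions depending only on $p$ give
\begin{equation}\label{mean}
\frac1{2\pi}\int_\s B(q,p)\,dq=\frac\lambda2\qquad\text{for almost all }p.
\end{equation}
Hence $\lambda>2\Gamma_M$, where $\Gamma_M:=\esssup\Gamma$. The laminar solutions are the pairs $(\lambda,H_\lambda)$ with $\lambda>2\Gamma_M$ and
\[
H_\lambda(p):=\int_{p_0}^p\frac{dt}{a(t)},\qquad a:=(\lambda-2\Gamma)^{1/2}.
\]
For $k\ge0$ let
\begin{equation}\label{D}
D(\lambda,k):=\min\Big\{\int_{p_0}^0(a^3\phi'^2+k^2a\phi^2)\,dp:\ \phi\in H^1((p_0,0)),\ \phi(p_0)=0,\ \phi(0)=1\Big\}.
\end{equation}
We call an integer $k\ge1$ \emph{admissible} if the dispersion relation
\begin{equation}\label{DR}
D(\lambda,k)=g+\sigma k^2
\end{equation}
has a root $\lambda>2\Gamma_M$. The root is then unique, cf. Lemma \ref{L:D}, and is denoted by $\lambda_k$. Admissibility means precisely that the problem linearized at some laminar flow has a solution of wave number $k$.

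\begin{thm}[Existence result]\label{MT}
Let $\Gamma\in L_\infty((p_0,0))$ and let $n$ be admissible. There is a connected set $\cC_n\subset\R\times W^1_\infty(\0)$ of weak solutions of \eqref{PB}, even and $2\pi/n$-periodic in $q$, with the following properties.
\begin{itemize}
\item[$(i)$] $\cC_n$ contains $(\lambda_n,H_{\lambda_n})$ and a sequence of non-laminar solutions along which $\|h_p\|_\infty\to\infty$, that is, $\esssup u\to c$.
\item[$(ii)$] For each solution in $\cC_n$, the map $h(\cdot,p)$ is real-analytic for all $p\in[p_0,0]$. If $\gamma=\Gamma'\in L_r((p_0,0))$ with $1\le r\le\infty$, then $h\in W^2_r(\0)$.
\item[$(iii)$] If $\lambda_k\ne\lambda_n$ for all admissible multiples $k>n$ of $n$, then $\cC_n$ is a real-analytic curve near $(\lambda_n,H_{\lambda_n})$. The other points of this curve are symmetric waves of minimal period $2\pi/n$ with one crest and one trough per period.
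\end{itemize}
All sufficiently large $n$ are admissible and satisfy the hypothesis of $(iii)$.
\end{thm}

\begin{cor}\label{C:1}
If $\gamma=0$, then every $n\ge1$ is admissible and $\|\eta'\|_\infty$ is unbounded on $\cC_n$.
\end{cor}

\begin{rem}
The assumption on $\Gamma$ cannot be relaxed. If \eqref{WF} has a solution with $U,V\in L_\infty$ for some integrable $\Gamma$, then $\Gamma$ is bounded by \eqref{mean}. For $\gamma\in L_\infty$, parts $(ii)$ and $(iii)$ give the main theorem of \cite{MM14}. Part $(i)$ concerns the whole connected set. We do not assert that $\cC_n$ avoids the other laminar flows, that the number of crests is constant on it, or that the sequence in $(i)$ converges.
\end{rem}

\section{An equivalent equation for the wave profile}\label{Sec:3}

Since $h_p$ is no more regular in $p$ than $\Gamma$, we measure smoothness in the horizontal direction. We write $H^s:=H^s(\s)$ and $L_r(H^s):=L_r((p_0,0),H^s)$, and we introduce the Banach spaces
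\begin{gather*}
Z:=L_2(H^2)\cap L_\infty(H^1),\qquad E:=\{f: f,\,f_q\in H^1(\0)\},\\
X:=\{h\in H^1(\0):\nabla h\in Z^2,\ h(\cdot,p_0)=0\}.
\end{gather*}
We have $Z\subset L_\infty(\0)$ and $\|f_qg_q\|_2\le\|f_q\|_{L_\infty(L_2)}\|g_q\|_{L_2(L_\infty)}$ for $f,g\in Z$. So $Z$ is a Banach algebra, and it is stable under composition with functions that are smooth on the closure of the range. Since $E\subset C^{1/2}([p_0,0],H^1)$, the space $E$ embeds in $Z$ and, compactly, in $C(\ov\0)$. If $h\in X$, then $h_q\in E$ and $h(\cdot,0)\in H^{5/2}$.

\begin{lemma}\label{L:lin}
Let $A\in Z^{2\times2}$ be uniformly positive definite, $f\in Z^2$, and $\varphi\in H^{5/2}$. Then the solution $w\in H^1(\0)$ of
\[
\dv(A\nabla w-f)=0,\qquad w(\cdot,0)=\varphi,\qquad w(\cdot,p_0)=0
\]
belongs to $X$.
\end{lemma}
\begin{proof}
After mollifying $A,f,\varphi$ in $q$, it suffices to bound $\|w\|_X$ in terms of their norms and the ellipticity constant, assuming that all their $q$-derivatives are bounded. Difference quotients then give $\p_q^j\nabla w\in L_2$ for all $j$. Put $G:=(A\nabla w-f)_2$. Then
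\begin{equation}\label{flux}
G_p=-\p_q(A\nabla w-f)_1,\qquad w_p=(G+f_2-A_{21}w_q)/A_{22},
\end{equation}
so that $G,w_q\in E$ and $K:=\|\nabla w\|_\infty<\infty$. The energy estimate gives $\|\nabla w\|_2\le C$. By interpolation in $q$ we have, for every $\delta>0$,
\begin{align*}
\|\p_q^2(A\nabla w)-A\nabla w_{qq}\|_2&\le\|A_{qq}\|_2K+2\|A_q\|_{L_\infty(L_2)}\|\nabla w_q\|_{L_2(L_\infty)}\\
&\le CK+\delta\|\nabla w_{qq}\|_2+C_\delta.
\end{align*}
The energy estimate for $w_{qq}$, whose trace is $\varphi''\in H^{1/2}$, now yields $\|\nabla w_{qq}\|_2\le C(1+K)$. Hence $\|G\|_E+\|w_q\|_E\le C(1+K)$. As $E\subset C(\ov\0)$ is compact, Ehrling's lemma and \eqref{flux} give
\[
K\le C(1+\|G\|_\infty+\|w_q\|_\infty)\le K/2+C.
\]
Thus $G$ and $w_q$ are bounded in $E$, and $w_p$ is bounded in $Z$ by \eqref{flux}.
\end{proof}

Let $\cL(p,\xi):=(1+\xi_1^2)/(2\xi_2)-\Gamma(p)\xi_2$ for $\xi_2>0$. Then $(V,-B)=\nabla_\xi\cL(p,\nabla h)$, and the Hessian $\nabla^2_\xi\cL$ is positive definite and independent of $p$. Therefore, for two height functions $h$ and $\tilde h$,
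\begin{equation}\label{diff}
(V-\tilde V,\,\tilde B-B)=\ov A\,\nabla(h-\tilde h),
\end{equation}
where $\ov A$ is an average of Hessians. Its ellipticity constants depend only on bounds for $h_q,h_p,1/h_p$ and their counterparts for $\tilde h$.

\begin{prop}\label{P:red}
The map $h\mapsto h(\cdot,0)$ is a bijection from
\[
\cM:=\{h\in X:\essinf h_p>0,\ V_q=B_p\}
\]
onto an open set $\cO\subset H^{5/2}$. Its inverse $\eta\mapsto h[\eta]\in X$ and the corresponding map $\eta\mapsto B[\eta]\in E$ are real-analytic.
\end{prop}
\begin{proof}
Injectivity follows by testing the difference of two equations with $h-\tilde h$ and using \eqref{diff}. Give $Y:=\{\dv f:f\in Z^2\}$ the quotient norm. The map $h\mapsto(V_q-B_p,h(\cdot,0))\in Y\times H^{5/2}$ is real-analytic on the open subset of $X$ where $\essinf h_p>0$. Its derivative is an isomorphism by Lemma \ref{L:lin}, so the analytic inverse function theorem applies. Finally, $B\in Z$ and $B_p=V_q\in L_2(H^1)$ depend analytically on $\eta$.
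\end{proof}

Following \cite{MM14}, we invert $1-\p_q^2$ in the boundary condition. For $\eta\in\cO$, the pair $(\lambda,h[\eta])$ is a weak solution if and only if
\begin{equation}\label{FP}
\eta=\cK(\lambda,\eta):=(1-\p_q^2)^{-1}\Big[\eta-\frac{(1+\eta'^2)^{3/2}}\sigma\Big(B[\eta](\cdot,0)+g(\eta-d)-\frac\lambda2\Big)\Big].
\end{equation}
The map $\cK:\R\times\cO\to H^3$ is real-analytic, and hence locally compact as a map into $H^{5/2}$. It commutes with translations and with the reflection $q\mapsto-q$. In particular, the profile of a solution, regarded as an element of $H^3\subset C^2(\s)$, depends continuously on $(\lambda,h)\in\R\times X$.

\section{Bifurcation from laminar flows}\label{Sec:4}

\begin{lemma}\label{L:D}
We have $\p_\lambda D>0$, and an integer $k\ge1$ is admissible exactly when $\inf_\lambda D(\lambda,k)<g+\sigma k^2$. All large $k$ are admissible, and $\lambda_k\to\infty$. If $D(\lambda,0)>g$, which holds for large $\lambda$, then \eqref{DR} has at most one root $k>0$.
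\end{lemma}
\begin{proof}
The minimizer $\phi_k$ in \eqref{D} depends analytically on $\lambda$, and
\[
\p_\lambda D=\int_{p_0}^0\Big(\frac32a\phi_k'^2+\frac{k^2}{2a}\phi_k^2\Big)dp>0.
\]
With $\ov a:=\|a\|_\infty$ we have
\[
\Big(\int_{p_0}^0a^{-3}\,dp\Big)^{-1}=D(\lambda,0)\le D(\lambda,k)\le\ov a^2k\coth(k|p_0|/\ov a).
\]
So $D\to\infty$ as $\lambda\to\infty$, while $D=O(k)$ as $k\to\infty$, uniformly for bounded $\lambda$. This proves all claims but the last. For the last, note that $D-g-\sigma k^2$ is a concave function of $k^2$ which is positive at $0$.
\end{proof}

We now linearize \eqref{FP} at $\eta=H_\lambda(0)$. The derivative $w$ of $h[\eta]$ in the direction $\cos kq$ solves $(aw_q)_q+(a^3w_p)_p=0$, so $w=\phi_k(p)\cos kq$. The derivative of $B$ is $-a^3w_p$, and its trace is $-D(\lambda,k)\cos kq$. Consequently, $I-\p_\eta\cK$ is the Fourier multiplier with symbol
\begin{equation}\label{symb}
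-\frac{D(\lambda,0)}\sigma\quad\text{for }k=0,\qquad\frac{g+\sigma k^2-D(\lambda,k)}{\sigma(1+k^2)}\quad\text{for }k\ge1.
\end{equation}
Because the parameter is $\lambda$ rather than $Q$, the mode $k=0$ never degenerates.

Let $\cS_n\subset\R\times X$ consist of all non-laminar, even, $2\pi/n$-periodic solutions, together with the points $(\lambda_k,H_{\lambda_k})$, where $k$ runs through the admissible multiples of $n$. By \eqref{symb} and the implicit function theorem, $\cS_n$ is closed in the set of all solutions in $\R\times X$. For admissible $n$ we define $\cC_n$ as the connected component of $\cS_n$ that contains $(\lambda_n,H_{\lambda_n})$.

\begin{thm}[Local bifurcation]\label{T:LB}
Let $k$ be an admissible multiple of $n$, and assume that $\lambda_l\ne\lambda_k$ for all other admissible multiples $l$ of $n$. Near $(\lambda_k,H_{\lambda_k})$, the set $\cS_n$ is a real-analytic curve $t\mapsto(\lambda(t),h[\eta(t)])$ with $\lambda(0)=\lambda_k$ and
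\[
\eta(t)=H_{\lambda(t)}(0)+t\cos kq+O(t^2)\qquad\text{in }H^3.
\]
For small $t\ne0$, the profile $\eta(t)$ has exactly $2k$ critical points in $\s$.
\end{thm}
\begin{proof}
On even $2\pi/n$-periodic functions, $I-\p_\eta\cK$ is a Fredholm operator of index zero. By \eqref{symb}, its kernel at $\lambda_k$ is spanned by $\cos kq$, and the transversality condition reduces to $\p_\lambda D\ne0$. The theorem of Crandall and Rabinowitz \cite{CR71} provides the curve, which is analytic in $H^3$ by \eqref{FP}. The last claim follows from $H^3\subset C^2(\s)$.
\end{proof}

\section{Regularity of Lipschitz solutions}\label{Sec:5}

\begin{thm}[Regularity result]\label{MT2}
Let $\Gamma\in L_\infty((p_0,0))$ and let $(\lambda,h)$ be a weak solution of \eqref{PB}. Then $h\in X$, and there is $L>0$ such that
\[
\|\p_q^mh\|_{W^1_\infty(\0)}\le L^{m+1}m!\qquad\text{for all }m\ge0.
\]
Moreover, $h_q$ and $B$ are Lipschitz continuous. If $\Gamma'\in L_r$ with $1\le r\le\infty$, then $h\in W^2_r(\0)$.
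\end{thm}

We use Meyers' estimate \cite{Me63} in the following form. Let $w\in H^1$ solve $\dv(A\nabla w)=0$ in a bounded $C^1$ domain, with $A$ bounded, measurable, and uniformly positive definite, and with Lipschitz boundary values $\varphi$. Then
\[
\|\nabla w\|_r\le C\|\varphi\|_{W^1_\infty},
\]
where $r>2$ and $C$ depend only on the domain and the ellipticity constants. The estimate also holds locally, up to the boundary, if $\|w\|_\infty$ is added on the right.

\begin{lemma}\label{L:reg}
Every weak solution satisfies $h\in\cM$. The norms of $h_q$ and $B$ in $E$, and that of $\eta$ in $H^3$, are bounded in terms of bounds for $\lambda$, $h_q$, $h_p$, and $1/h_p$.
\end{lemma}
\begin{proof}
In \eqref{WF} take $\phi=\varphi(q)\chi(p/t)$, with a cut-off function satisfying $\chi(0)=1$, and let $t\to0$. This gives $|\int\varphi'\eta'(1+\eta'^2)^{-1/2}dq|\le C\|\varphi\|_1$, so $\eta\in W^2_\infty(\s)$.

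Write $\delta f:=f(\cdot+t,\cdot)-f$. By \eqref{diff}, $\delta h/t$ solves a uniformly elliptic equation, and its boundary values are uniformly Lipschitz. Meyers' estimate gives $h_q\in W^1_r(\0)$ for some $r>2$. With $A:=\nabla^2_\xi\cL(\nabla h)$ we obtain
\begin{equation}\label{conj}
(B_p,-B_q)=(V_q,-B_q)=A\nabla h_q.
\end{equation}
Hence $B\in W^1_r(\0)$. The second equation of \eqref{PB} therefore holds in the sense of traces, and it shows that $\eta\in H^{5/2}$.

Put $f:=(h_q,B)$. The identity
\begin{equation}\label{hp}
h_p=\Big(\frac{1+h_q^2}{2B-2\Gamma}\Big)^{1/2}
\end{equation}
implies $|\delta A|\le C|\delta f|$. The field \eqref{conj} is divergence free. So the energy estimate for $\delta h_q$, followed by \eqref{conj}, gives
\[
\|\nabla\delta f\|_2\le C\|\nabla h_q\|_r\|\delta f\|_{2r/(r-2)}+C\|\delta\eta'\|_{H^{1/2}}.
\]
Since $H^1(\0)\subset L_{2r/(r-2)}(\0)$ is compact, Ehrling's lemma yields
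\[
\|\nabla\delta f\|_2\le C\|\delta f\|_2+C|t|\le C|t|.
\]
Thus $f\in E^2$. Now $h_p\in Z$ by \eqref{hp}, and $\eta\in H^3$ by the boundary condition.
\end{proof}

\begin{cor}\label{C:comp}
A sequence of weak solutions for which $\lambda$, $h_q$, $h_p$, and $1/h_p$ are uniformly bounded has a subsequence that converges in $\R\times X$ to a weak solution. In particular, $X$ and $W^1_\infty(\0)$ induce the same topology on the set of weak solutions.
\end{cor}
\begin{proof}
Along a subsequence, $\lambda$ converges, $h_q$ and $B$ converge uniformly, and $\eta$ converges in $H^{5/2}$. By \eqref{hp}, $h_p$ converges in $L_\infty$. The limit is a weak solution, so its profile lies in $\cO$, and Proposition \ref{P:red} gives convergence in $X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MT2}]
We exploit translation invariance, as in Angenent's parameter trick \cite{An90} and its use for water waves in \cite{CE11}. Let $\Pi$ be the projection onto the Fourier modes $|k|\le k_0$. As $\p_\eta\cK(\lambda,\eta)$ maps into $H^3$, the operator $(I-\Pi)\p_\eta\cK(\lambda,\eta)$ has norm less than one on $H^{5/2}$ if $k_0$ is large. Then
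\[
\tilde\eta\mapsto\tilde\eta-(I-\Pi)\cK(\lambda,\tilde\eta)
\]
is an analytic diffeomorphism near $\eta$. It sends $\eta(\cdot+t)$ to $\Pi\eta(\cdot+t)$, which is analytic in $t$. Hence $t\mapsto h(\cdot+t,\cdot)=h[\eta(\cdot+t)]\in X$ is analytic near $t=0$. Its Taylor coefficients are $\p_q^mh/m!$, and the estimate follows. The case $m=1$ and \eqref{conj} show that $h_q$ and $B$ are Lipschitz. The last claim follows from \eqref{hp}.
\end{proof}

\section{Uniqueness of Crapper's waves}\label{Sec:6}

Irrotational capillary waves on deep water are described by a holomorphic function $F=\tau-i\theta$ of the complex potential $\zeta=\xi-it$, $t>0$. Here $e^\tau$ is the speed of the flow and $\theta$ its inclination. Let $\C_-$ be the lower half-plane. After scaling, the boundary condition is
\begin{equation}\label{LC}
\theta_\xi=\sinh\tau\qquad\text{on }\R.
\end{equation}

\begin{thm}\label{T:Cr}
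Let $F=\tau-i\theta$ be bounded and continuous in $\ov{\C_-}$ and holomorphic in $\C_-$. Assume that $\theta|_\R$ is of class $C^1$ and satisfies \eqref{LC}. Then there are $\beta\in\R$ and $\alpha\in\C$ with $|\alpha|<1$ such that
\begin{equation}\label{Cr}
F(\zeta)=i\beta+2\log\frac{1+\alpha e^{-ik\zeta}}{1-\alpha e^{-ik\zeta}},\qquad k=\frac{1+|\alpha|^2}{1-|\alpha|^2}.
\end{equation}
\end{thm}

We associate with $F$ two holomorphic maps into the unit disc that have the same critical points. We then compare the metrics they induce, as in Heins' theorem \cite{He62} that a finite Blaschke product is determined, up to an automorphism of the disc, by its critical points. For an earlier function-theoretic treatment of the capillary boundary condition, see Crowdy \cite{Cw00}.

\begin{proof}
Since $\theta|_\R$ is Lipschitz, $F$ is uniformly H\"older continuous. By \eqref{LC} and the Schauder estimates, $F'$ is then bounded and continuous in $\ov{\C_-}$. Together with Cauchy's estimate, this gives $|F'|\le C/(1+t)$.

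Let $\omega:=e^F$, and let $(\Theta_1,\Theta_2)$ solve the linear system
\begin{equation}\label{sys}
\Theta_1'=-\frac i2(\Theta_1+\omega\Theta_2),\qquad\Theta_2'=-\frac i2(\Theta_2+\omega^{-1}\Theta_1)\qquad\text{in }\ov{\C_-},
\end{equation}
with $\Theta_1(0)=e^{-i\theta(0)}$ and $\Theta_2(0)=1$. Note that $\Theta_1'=\omega\Theta_2'$. On $\R$ we have
\[
\Theta_j(\xi)=\Theta_j(0)\exp\Big(-i\int_0^\xi c_j\Big),\qquad c_1:=\frac{1+e^\tau}2,\quad c_2:=\frac{1+e^{-\tau}}2.
\]
Indeed, by \eqref{LC} the quotient of these two functions is $e^{-i\theta}$, and so they solve \eqref{sys}. In particular $|\Theta_j|=1$ on $\R$.

The functions $f_1:=e^{-F/2}\Theta_1$ and $f_2:=e^{F/2}\Theta_2$ satisfy
\[
\p_t(|f_1|^2+|f_2|^2)\le-|f_1+f_2|^2+|F'|\,(|f_1|^2+|f_2|^2).
\]
Hence the $\Theta_j$ grow at most polynomially. They are not constant, so the Phragm\'en--Lindel\"of principle gives $|\Theta_j|<1$ in $\C_-$. By \eqref{sys}, $\Theta_j''$ is bounded, and therefore
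\begin{equation}\label{exp}
1-|\Theta_j(\xi-it)|^2=2c_j(\xi)t+O(t^2)\qquad\text{as }t\to0,
\end{equation}
uniformly in $\xi$. By \eqref{exp} and the maximum principle, $|\Theta_j|$ stays away from $1$ in each half-plane $t\ge t_0>0$. Consequently,
\[
w:=\tau+\log\frac{1-|\Theta_2|^2}{1-|\Theta_1|^2}
\]
is bounded. It tends to zero on $\R$, because $c_1/c_2=e^\tau$. With $\rho_j:=|\Theta_j'|/(1-|\Theta_j|^2)$ we have $\rho_1=e^w\rho_2$ and
\[
\Delta w=4(\rho_1^2-\rho_2^2)=4\rho_2^2(e^{2w}-1).
\]
Thus $w^2$ is a bounded subharmonic function with zero boundary values, and $w=0$.

So $\rho_1=\rho_2$. Near a point where $\Theta_2'\ne0$, the map $\Theta_1\circ\Theta_2^{-1}$ is a holomorphic local isometry of the Poincar\'e disc. Hence $\Theta_1=\chi\circ\Theta_2$ for an automorphism $\chi$ of the disc. Multiplying both $\Theta_j$ by the same unimodular constant, we may assume that
\[
\chi(z)=e^{i\beta}\frac{z-b}{1-bz},\qquad b=\frac{2r}{1+r^2},\qquad 0\le r<1.
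\]
Now $\omega=\chi'(\Theta_2)$, and the second equation of \eqref{sys} becomes
\[
\Theta_2'=-i\,\frac{1+r^2}{(1-r^2)^2}\,(\Theta_2-r)(1-r\Theta_2).
\]
Therefore $T:=(\Theta_2-r)/(1-r\Theta_2)$ satisfies $T'=-ikT$ with $k=(1+r^2)/(1-r^2)$, and $|T(0)|=1$. Finally,
\[
\omega=e^{i\beta}\frac{1-b^2}{(1-b\Theta_2)^2}=e^{i\beta}\Big(\frac{1+rT}{1-rT}\Big)^2,
\]
which is \eqref{Cr} with $\alpha=rT(0)$.
\end{proof}

\section{A priori estimates and waves of large speed}\label{Sec:7}

From now on we normalize $\Gamma$ so that $\Gamma\ge0$. Let $\nu:=(U^2+V^2)^{1/2}$ be the relative speed of the flow. For $M>0$ we denote by $\cW_M$ the set of weak solutions with
\begin{equation}\label{H}
|\eta-d|\le M\qquad\text{and}\qquad\Gamma\le M\nu^2\quad\text{almost everywhere}.
\end{equation}
A set of solutions on which $h_p$ is bounded lies in some $\cW_M$, since $0<\eta\le|p_0|\|h_p\|_\infty$ and $\nu\ge1/h_p$. Constants in this section may depend on $M$ and on the fixed data. We pass freely between the variables $(q,p)$ and $z=x+iy$, which are related by a bi-Lipschitz map.

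\medskip\paragraph{\bf Elliptic equations for the flow}
The derivatives along and normal to the streamlines are $\p_s=\cos\theta\,\p_q$ and $\p_\perp=-\sin\theta\,\p_q+\nu\p_p$. Insert $\nu\nu_q=B_q$ into the identities
\[
B_p=(\nu\sin\theta)_q,\qquad(\tan\theta)_p=\big(1/(\nu\cos\theta)\big)_q.
\]
This gives $\p_\perp B=\nu^2\p_s\theta$ and $\p_sB=-\nu^2\p_\perp\theta$, which is the intrinsic form of the Euler equations. Setting
\[
\tau:=\tfrac12\log(2B),\qquad F:=\tau-i\theta,\qquad b:=\frac{\nu^2}{2B}=1-\frac\Gamma B,
\]
we arrive at
\begin{equation}\label{Bel}
\tau_x=-b\theta_y,\qquad\tau_y=b\theta_x,\qquad\frac1{1+2M}\le b\le1.
\end{equation}
We reflect the flow across the bed, with $h,\theta,V$ odd and $\tau,B,\Gamma$ even. Then $\dv(b\nabla\theta)=0$ and $\dv(b^{-1}\nabla\tau)=0$ in the doubled domain. (The equation for the flow angle is also the starting point of \cite{HN17}.) By the maximum principle \cite[Chapter 8]{GT01}, the extrema of $\tau$ and the maximum of $|\theta|$ are attained on the surface.

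By \eqref{mean} and \eqref{PB}, there is a periodic function $\Psi$ with
\[
\Psi_q=B-\frac\lambda2,\qquad\Psi_p=V,\qquad\Psi(q,0)=\sigma\sin\theta(q,0)-g\int_0^q(\eta-d).
\]
In the physical variables,
\begin{equation}\label{Psi1}
\Psi_x-i\Psi_y=\tfrac12\big((U-iV)^2-\lambda\big)+\Gamma.
\end{equation}
Applying \eqref{diff} with $\tilde h=H_\lambda$, we find $(\Psi_p,-\Psi_q)=\ov A\nabla(h-H_\lambda)$. Hence $\dv(\ov A\nabla\Psi/\det\ov A)=0$ in the doubled strip, where $\Psi$ is even. The maximum principle gives
\begin{equation}\label{Psi2}
\|\Psi\|_\infty\le\sigma\|\theta\|_\infty+g\int_\s|\eta-d|\,dq.
\end{equation}

We also need a geometric observation. If $\kappa\ge-1/R$, then every disc of radius $R$ tangent to the surface from below lies under the surface. This follows by comparing $\sin\theta$, whose $x$-derivative is $\kappa$, with the same quantity for the upper semicircle. Similarly, $\kappa\le1/R$ gives tangent discs above the surface.

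Thus, if $|\kappa|\le C$ and $\eta\ge1/C$, the doubled domain is uniformly of class $C^{1,1}$. Meyers' estimate for $\theta$ and \eqref{Bel} then yield some $r>2$ with
\begin{equation}\label{Mey}
\|\nabla F\|_{L_r}\le C(\|\theta\|_\infty+\|\kappa\|_\infty)\qquad\text{on the part of the fluid in any unit disc}.
\end{equation}
By Morrey's inequality, the same bound holds for the local H\"older seminorms of $F$, up to the surface.

\medskip\paragraph{\bf Rescaled limits}
Consider a sequence in $\cW_M$ and numbers $\mu_j\to\infty$ with $\max B_j\le C\mu_j$. We multiply lengths by $\mu_j/\sigma$ and divide velocities by $\mu_j^{1/2}$. We keep the old names for the new quantities and often omit the index $j$. Then $\sigma=1$, the period is proportional to $\mu$, the flux $|p_0|$ is proportional to $\mu^{1/2}$, and
\begin{equation}\label{scal}
\Gamma=O(\mu^{-1}),\quad g=O(\mu^{-2}),\quad g|\eta-d|=O(\mu^{-1}),\quad B+\lambda+|\kappa|+|\Psi|\le C.
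\end{equation}
Since $|\nabla p|=\nu\le C$, a point on the streamline $p$ has distance at least $|p|/C$ from the surface. In particular, the depth tends uniformly to infinity and \eqref{Mey} applies.

Choose surface points at which $\tau_j$ is bounded, and move them to the origin. Along a subsequence, $\lambda_j\to\lambda_\infty$ and the fluid domains converge locally to an open set, their boundaries converging in $C^1$. Let $\0_\infty$ be the component of this set that has $0$ on its boundary. It contains the vertical half-line below each of its points, so it is simply connected.

By \eqref{Mey}, a further subsequence of $F_j$ converges, locally uniformly up to the boundary, to a function $F=\tau-i\theta$ on $\ov{\0_\infty}$. As $b_j\to1$ locally uniformly, $F$ is holomorphic. The function $\omega:=e^F$ is bounded and is the limit of $U_j-iV_j$. The functions $p_j$ converge to $\im W$, where $W'=\omega$. We have $\im W<0$ in $\0_\infty$ and $\im W=0$ on $\p\0_\infty$. On each boundary curve, $\theta\in[-\pi/2,\pi/2]$ is the tangent angle. With $s$ the arc length and $\xi:=\re W$,
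\begin{equation}\label{lim}
2\theta_s=e^{2\tau}-\lambda_\infty,\qquad d\xi=e^\tau ds.
\end{equation}

\begin{lemma}\label{L:B}
There is $C>0$ such that $B\le C(1+\lambda)$ for all solutions in $\cW_M$.
\end{lemma}
\begin{proof}
Otherwise there is a sequence with $\mu_j:=2\max B_j\to\infty$ and $\lambda_j/\mu_j\to0$. Rescale it, with the origin at a surface point where $B_j$ is maximal. Then $\lambda_\infty=0$. By \eqref{lim}, $\theta$ increases strictly along the boundary curve $\Sigma$ through $0$. So $\Sigma$ bounds an unbounded convex set, and $|\theta|<\pi/2$ on $\Sigma$.

The rescaled curvatures satisfy $\kappa_j\ge-o(1)$. By the observation on tangent discs, $\0_\infty$ contains the open half-plane below each tangent line of $\Sigma$. Hence $\0_\infty$ is the exterior of the convex set.

Map $\0_\infty$ conformally onto $\C_-$, fixing infinity. A positive harmonic function in $\C_-$ that vanishes on $\R$ is a multiple of $-\im\zeta$. Therefore $W$ itself is such a conformal map. As a function of $\zeta=W$, the bounded holomorphic function $\omega$ satisfies
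\[
\int_\R|\omega|\,d\xi=\int_\Sigma e^{2\tau}ds=2\int_\Sigma\theta_s\,ds\le2\pi.
\]
It thus belongs to the Hardy space with exponent one, and so $\int_\R\omega\,d\xi=0$. This is impossible, since $\re\omega=e^\tau\cos\theta>0$.
\end{proof}

\begin{prop}\label{P:fast}
There is $\lambda_*$ such that, for every non-laminar solution in $\cW_M$ with $\lambda\ge\lambda_*$, all critical points of $\eta$ are nondegenerate. Their number in $\s$ tends to infinity as $\lambda\to\infty$, uniformly among these solutions.
\end{prop}
\begin{proof}
Take any sequence of non-laminar solutions in $\cW_M$ with $\lambda_j\to\infty$. By Lemma \ref{L:B} we may rescale with $\mu_j:=\lambda_j$, after which $\lambda=1$. Let $\e=\e_j:=\|F_j\|_\infty>0$.

\smallskip\emph{Step 1: $\tau$ is bounded.}
As $|\theta|<\pi/2$, every arc of the surface of length $4\pi$ contains a point where $\kappa\ge-1/4$. At that point $B\ge1/5$ if $j$ is large. By \eqref{Mey}, $\tau\ge-C$ on the surface, and hence everywhere. Thus $\e\le C$, the speed $\nu$ lies between two positive constants, and $a=(1-2\Gamma)^{1/2}\to1$ uniformly. Since $\nu^2-a^2=e^{2\tau}-1$, we have
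\begin{equation}\label{Ua}
|\nu-a|+|U-a|+|V|\le C|F|.
\end{equation}

\smallskip\emph{Step 2: gravity is negligible.}
The function $\ell(p):=\max_q(h-H_\lambda)(q,p)$ is Lipschitz and vanishes at $p_0$. If the maximum at level $p$ is attained at $q$, then $\theta(q,p)=0$ and, for $p'<p$,
\[
\ell(p)-\ell(p')\le\int_{p'}^p\Big(\frac1{\nu\cos\theta}-\frac1a\Big)(q,t)\,dt.
\]
As $\theta$ is continuous, \eqref{Ua} gives $\ell'\le C\e$ almost everywhere. The minimum is treated in the same way. Hence $|\eta-d|\le C\e|p_0|\le C\e\mu^{1/2}$. By \eqref{scal}, \eqref{Psi2}, and the boundary condition,
\begin{equation}\label{small}
g|\eta-d|=o(\e),\qquad g(\eta-d)^2=o(\e^2),\qquad|\Psi|+|\kappa|\le C\e.
\end{equation}
In particular, the right-hand side of \eqref{Mey} is at most $C\e$.

\smallskip\emph{Step 3: decay with depth.}
Fix $R>0$, and let $z_j$ be a point of the streamline $p=-R$ where $|\theta_j|$ is largest. On the disc of radius $R/C$ about $z_j$, subsequences of $F_j$ and $\Psi_j$ converge. By \eqref{Psi1}, the limit $\Psi$ is harmonic and $\Psi_x-i\Psi_y=(\omega^2-1)/2$. Since $|\Psi|\le C$, we get $|\omega^2-1|\le C/R$ at the centre. We fix $R$ so large that this forces $|\theta|<\pi/4$. By the maximum principle, $|\theta_j|\le\pi/4$ in the region $p\le-R$ for large $j$.

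In this region and its mirror image, $h_q$, $h_p$, and $1/h_p$ are uniformly bounded. So $\Psi$, $\tau$, and $\theta$ solve uniformly elliptic equations in divergence form in the variables $(q,p)$, and $|F|\le C|\nabla\Psi|$. For $p_0\le p\le-2R$, we apply Caccioppoli's inequality to $\Psi$ in the disc of radius $|p|/2$ about $(q,p)$. By \eqref{small}, the mean value of $|F|^2$ over the concentric disc of half this radius is at most $C\e^2/p^2$. The local maximum principle \cite[Theorem 8.17]{GT01} for $\tau$ and $\theta$ now gives
\begin{equation}\label{decay}
|F|\le\frac{C\e}{1+|p|}\qquad\text{for }p_0\le p\le0,
\end{equation}
the range $p\ge-2R$ being trivial.

\smallskip\emph{Step 4: a conserved quantity.}
We use the flow force \cite{BL54}, measured relative to the laminar flow as in \cite{KLW21}. Put $e:=((1-ah_p)^2-h_q^2)/(2h_p)$. Using $V_q=B_p$ and $a^2=1-2\Gamma$, one computes
\[
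e_q=-h_qB_p-(B-\tfrac12)h_{pq}=-\big(h_q(B-\tfrac12)\big)_p.
\]
On the surface, $h_q(B-\frac12)=-(\cos\theta)_q-g(\eta-d)\eta'$. Therefore
\begin{equation}\label{S}
S:=\frac12\int_{\rm bed}^{\rm surface}\big((U-a)^2-V^2\big)\,dy+\Big[1-\cos\theta-\frac g2(\eta-d)^2\Big]_{\rm surface}
\end{equation}
has the same value on every vertical line. By \eqref{Ua} and \eqref{decay}, for $R'\ge R$ the part of the line where $p\le-R'$ contributes at most $C\e^2/R'$. Together with \eqref{small}, this lets us pass to the limit in $S_j/\e_j^2$ below.

\smallskip\emph{Step 5: the limits.}
Pass to a subsequence along which $\e_j\to\e_\infty$ and $S_j/\e_j^2\to S_\infty\in[-\infty,\infty]$. Choose arbitrary surface points as origins. By \eqref{Mey}, a further subsequence of $F_j/\e_j$ converges to a holomorphic function $G$ on $\0_\infty$, locally uniformly up to the boundary. We claim that one of the following holds:
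\begin{itemize}
\item[(a)] $G=0$ and $S_\infty=0$;
\item[(b)] $G(0)\ne0$, $\im G$ changes sign on the boundary curve through $0$, and $S_\infty>0$.
\end{itemize}

Assume first that $\e_\infty>0$, so that $G=F/\e_\infty$. Since $|W'|$ is bounded below, any lift under $W$ of a compact smooth path in $\C_-$ has finite length. Such a lift cannot reach $\p\0_\infty$, where $\im W=0$. So $W:\0_\infty\to\C_-$ is a covering map, and hence biholomorphic. Its inverse is Lipschitz, and $W$ extends to a homeomorphism of the closures.

By \eqref{lim} with $\lambda_\infty=1$, the function $F\circ W^{-1}$ satisfies \eqref{LC}. It is thus given by \eqref{Cr}, and $\beta=0$ by \eqref{decay}. If $\alpha\ne0$, it has no zeros and its imaginary part changes sign on $\R$. For any $\alpha$, there is a half-line $\xi=\text{const}$ on which $\alpha e^{-ik\zeta}$ is real. There $\theta=0$, so it corresponds to a vertical half-line in $\0_\infty$ that meets the boundary at a right angle. Evaluating \eqref{S} on this line gives
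\[
\e_\infty^2S_\infty=\frac12\int(e^\tau-1)^2\,dy.
\]
This is zero if $\alpha=0$ and positive otherwise.

Assume next that $\e_\infty=0$. Then $\0_\infty=\C_-$, and the boundary condition reads $\theta_s=\tau+o(\e)$ by \eqref{small}. As in the proof of Theorem \ref{T:Cr}, $G'$ is bounded and continuous up to $\R$, where $\im(G'+iG)=0$. By reflection and Liouville's theorem, $G'+iG$ is constant. The decay \eqref{decay} then gives $G=\alpha e^{-iz}$ for some $\alpha\in\C$. Since $U-a=\tau+o(\e)$ and $V=\theta+o(\e)$, evaluating \eqref{S} on $x=0$ yields
\[
S_\infty=\frac12\int_{-\infty}^0\re(\alpha^2)e^{2y}\,dy+\frac12(\im\alpha)^2=\frac{|\alpha|^2}4.
\]
The claim is proved.

\smallskip\emph{Step 6: conclusion.}
By the maximum principle, there are surface points where $|F_j|\ge\e_j/2$. Taking them as origins, we find that $S_\infty>0$. But $S_\infty$ does not depend on the origins, so (b) holds for every choice of them.

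Suppose that the first assertion of the proposition fails. Then we can choose the sequence and the origins so that $\theta_j(0)=\kappa_j(0)=0$. The boundary condition and \eqref{small} give $\tau_j(0)=o(\e_j)$, so $G(0)=0$. This contradicts (b).

Suppose that the second assertion fails. Then we can choose the sequence so that the number of critical points is bounded. The rescaled periods tend to infinity, so the surfaces contain arcs of diverging length on which $\theta_j$ has no zero. Placing the origins at their midpoints, we again contradict (b).
\end{proof}

\section{Global bifurcation}\label{Sec:8}

We use the theorem of Rabinowitz \cite{Ra71}, see also \cite[Section II.3]{Ki12}, in the following form. Consider a fixed point equation for a locally compact $C^1$ map on an open set, with a curve of trivial solutions. Suppose that, at a point of this curve, the kernel of the linearization is one-dimensional and a simple eigenvalue crosses zero transversally. Take the component of this point in the closure of the set of nontrivial solutions. If this component is compact, then it contains a second trivial solution. (The proof by the Leray--Schauder degree uses only a small neighbourhood of the compact component.)

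The next lemma applies this theorem in the class of highest symmetry, a familiar device in equivariant bifurcation theory.

\begin{lemma}\label{L:nc}
For admissible $n$, the set $\cC_n$ is not compact.
\end{lemma}
\begin{proof}
Suppose that $\cC_n$ is compact. As $\lambda_k\to\infty$, there is a largest multiple $k$ of $n$ with $(\lambda_k,H_{\lambda_k})\in\cC_n$. Since $\cS_k$ is a closed subset of $\cS_n$, the set $\cC_k$ is a compact subset of $\cC_n$. By the maximality of $k$, we have $\lambda_l\neq\lambda_k$ for all admissible multiples $l>k$ of $k$, and $(\lambda_k,H_{\lambda_k})$ is the only laminar flow in $\cC_k$. By \eqref{symb}, the theorem of Rabinowitz applies at $\lambda_k$ to \eqref{FP}, restricted to even $2\pi/k$-periodic functions. It gives a second laminar flow in $\cC_k$, a contradiction.
\end{proof}

\begin{lemma}\label{L:c}
Assume that $\cC_n\subset\cW_M$ for some $M$, and that $h_p$ is uniformly bounded on $\cC_n\cap\{\lambda\le\Lambda\}$ for each $\Lambda$. Then $\cC_n$ is compact.
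\end{lemma}
\begin{proof}
By Lemma \ref{L:B}, $\nu$ is bounded on $\cC_n\cap\{\lambda\le\Lambda\}$. Hence so are $1/h_p$ and $h_q=Vh_p$, and this set is compact by Corollary \ref{C:comp}. It remains to bound $\lambda$.

Increase the number $\lambda_*$ of Proposition \ref{P:fast} so that $\lambda_*>\lambda_n$ and $D(\lambda_*,0)>g$. On $\cC^*:=\cC_n\cap\{\lambda\ge\lambda_*\}$ we define an integer-valued function $N$. At a non-laminar solution, $N$ is the number of critical points of $\eta$ in $\s$. At $(\lambda_k,H_{\lambda_k})$ we set $N:=2k$, which is unambiguous by Lemma \ref{L:D}.

The function $N$ is locally constant. At non-laminar points this follows from Proposition \ref{P:fast}, since $\eta$ varies continuously in $C^2(\s)$. At laminar points it follows from Theorem \ref{T:LB}. Hence $N\le N_0$, for some $N_0$, on the compact set $\cC_n\cap\{\lambda=\lambda_*\}$.

The subset of $\cC^*$ where $N>N_0$ is closed in $\cC_n$. It is also open in $\cC_n$, because it does not meet $\{\lambda=\lambda_*\}$. It does not contain $(\lambda_n,H_{\lambda_n})$, so it is empty. Thus $N\le N_0$ on $\cC^*$. In particular, $\cC^*$ contains only finitely many laminar flows, and Proposition \ref{P:fast} bounds $\lambda$ on the rest of $\cC^*$.
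\end{proof}

\begin{proof}[Proof of Corollary \ref{C:1}]
Here $\Gamma=0$, and $D(\lambda,k)=\lambda k\coth(k|p_0|\lambda^{-1/2})\to0$ as $\lambda\to0$. So every $n$ is admissible. Suppose that $|\eta'|\le K$ on $\cC_n$. Then $\cC_n\subset\cW_{2\pi K}$, and $|\theta|\le\arctan K$ throughout the fluid.

Consider the solutions in $\cC_n$ with $\lambda\le\Lambda$. By Lemma \ref{L:B}, $B$ and $\kappa$ are bounded, and $\eta\ge|p_0|/\|\nu\|_\infty$ is bounded below. So \eqref{Mey} holds without rescaling. Since $\theta$ vanishes at a crest, we have $\|\theta\|_\infty\le C\|\kappa\|_\infty$. The oscillation of $\tau$ over the surface, and hence over the fluid, is therefore at most $C\|\kappa\|_\infty$. In view of \eqref{mean},
\[
B\ge\lambda/C\qquad\text{and}\qquad\|B-\lambda/2\|_\infty\le C\lambda\|\kappa\|_\infty.
\]
Evaluating the boundary condition at the extrema of $\eta$ gives $g|\eta-d|\le\|B-\lambda/2\|_\infty$. Hence
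\[
\sigma\|\kappa\|_\infty\le2\|B-\lambda/2\|_\infty\le C\lambda\|\kappa\|_\infty.
\]
For a non-laminar solution $\kappa\not\equiv0$, so $\lambda\ge\sigma/C$. The numbers $\lambda_k$ are bounded away from zero as well. Consequently, $h_p=1/(\sqrt{2B}\cos\theta)$ is bounded on $\cC_n\cap\{\lambda\le\Lambda\}$. Lemmas \ref{L:nc} and \ref{L:c} now contradict each other.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MT}]
If $h_p$ were bounded on $\cC_n$, then $\cC_n$ would lie in some $\cW_M$ and would be compact by Lemma \ref{L:c}. This contradicts Lemma \ref{L:nc}. On the laminar flows in $\cC_n$ the function $h_p$ is bounded, because $\inf_k\lambda_k>2\Gamma_M$. This proves $(i)$. Part $(ii)$ follows from Theorem \ref{MT2}, and part $(iii)$ from Theorem \ref{T:LB} with $k=n$ together with Corollary \ref{C:comp}. The final assertion is a consequence of Lemma \ref{L:D}.
\end{proof}

\end{document}
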